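\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[colorlinks]{hyperref}

\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\tD}{\widetilde{\mathcal{D}}}
\newcommand{\tU}{\widetilde{U}}
\newcommand{\tH}{\widetilde{H}}
\newcommand{\Weyl}{\mathsf{W}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\la}{\mathrm{la}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\ev}{\mathrm{ev}}
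\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Ver}{Ver}
\DeclareMathOperator{\Ad}{Ad}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{remark}[subsubsection]{Remark}

\begin{document}

\title[Overconvergent forms and completed cohomology]{Overconvergent forms on Shimura varieties are the highest weight vectors in a horizontal eigenspace of completed cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
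For an arbitrary Shimura variety of dimension $d$, we construct a cup product pairing between overconvergent automorphic forms and local cohomology on the Hodge--Tate flag variety, with values in completed cohomology of degree $d$. We exclude an explicit finite union of hyperplanes in weight space, which contains no holomorphic discrete series weight. In every other weight, the pairing identifies overconvergent forms, of any slope, with the maps from a generalized Verma module to an eigenspace for the horizontal action on locally analytic vectors. There is a similar isomorphism for forms defined over any smooth subvariety of the flag variety. We deduce that the pairing detects classical forms, we compute its kernel in discrete series and limit of discrete series weights for Siegel threefolds and ball quotients, and we prove a Hartogs theorem for automorphic forms. This extends theorems of Howe and Pan on the modular curve.
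\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We show that on any Shimura variety, and in almost every $p$-adic weight, a cup product identifies overconvergent automorphic forms with a space of highest weight vectors in middle degree completed cohomology (Theorem \ref{thm:A}). One can read off from these vectors whether a form is classical (Theorem \ref{thm:B}). There is no hypothesis on the prime $p$, on the group at $p$, on the slope, or on the Hecke eigenvalues.

Our model is a theorem of Howe \cite[Theorem A]{Howe} for the modular curve. Howe pairs overconvergent cusp forms of infinitesimal weight $k$ with a Verma module $V$ of local cohomology classes on $\bbP^1$. He proves that the resulting map to compactly supported completed cohomology is injective if $k\notin\bbZ_{\geq1}$, and that in classical weight $k\geq2$ its kernel is $S_k^\cl\otimes V'$, where $V'\subset V$ is the maximal proper submodule. Pan \cite[Theorems 1.0.1, 1.0.2, 5.4.2]{Pan} independently described the highest weight vectors in the completed cohomology of the modular curve, including in weight one.

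Pan's methods have since been developed for unitary Shimura curves \cite{QS} and Hilbert modular varieties \cite{Jiang}, and their foundations have been extended to all Shimura varieties by Rodr\'iguez Camargo \cite{RC}. The closest result to ours in higher dimension is the $p$-adic Eichler--Shimura theory of Boxer--Calegari--Gee--Pilloni \cite[\S4]{BCGP}. For Shimura varieties of Hodge type, it relates higher Coleman theory \cite{BP} to the Lie algebra hypercohomology of the complex of completed cohomology. Combined with the vanishing theorem of Lan--Pan \cite{LP}, it should give an abstract form of the isomorphism \eqref{eq:hw} below at ordinary points in Hodge type. The present work goes further in three ways:
\begin{enumerate}
\item The isomorphism is an explicit cup product, and it holds for every Shimura datum and at every point of the flag variety.
\item The point may be replaced by any smooth subvariety, so that analytic continuation of forms becomes a question about modules over the Lie algebra.
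\item We obtain classicality criteria without slope conditions, including in limit of discrete series weight.
\end{enumerate}
The results on Shimura varieties that we use are those of \cite{RC} and \cite{LP} recalled in \S\ref{ss:inputs}.

\subsection{Summary of the construction}\label{ss:summary}
Put $C=\mathbb{C}_p$. We fix a Shimura datum for a group $G$, of dimension $d\geq1$, an embedding of its reflex field in $C$, and a neat tame level $K^p$. We write:
\begin{enumerate}
\item $X$ for the topological space underlying the toroidally compactified Shimura variety over $C$ of tame level $K^p$ and infinite level at $p$, and $\calO^\la$ for its sheaf of locally analytic functions;
\item $\tH^{i,\la}=H^i(X,\calO^\la)$ for the locally analytic vectors in completed cohomology with coefficients in $C$, a module over $\fg=\mathrm{Lie}\,G_C$;
\item $\pi:X\to\Fl$ for the Hodge--Tate period map, where the flag variety $\Fl$ is regarded as a scheme over $C$, and $X_Y=\pi^{-1}(Y)$ for $Y\subset\Fl$;
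\item $x$ for an arbitrary point of $\Fl(C)$, and $P=MU$ for a Levi decomposition of its stabilizer, with Lie algebra $\fp=\fm\oplus\fu$;
\item $\fh\subset\fm$ for a Cartan subalgebra and $\Phi_\fu$ for the set of roots in $\fu$. We choose a positive system containing $\Phi_\fu$, with half-sum $\rho=\rho_\fm+\rho_\fu$.
\end{enumerate}

Let $W$ be a highest weight $\fm$-module, of highest weight $\kappa\in\fh^*$. Its \emph{parameter} is
\[ \Lambda=\kappa+\rho_\fm-\rho_\fu. \]
There is a $\fg$-equivariant sheaf $\calW$ near $x$ with fiber $W$. We call $W$ \emph{algebraic} if it is an irreducible representation of the usual central quotient $M^c$ of $M$ whose representations give automorphic vector bundles. In that case $\calW$ extends to $\Fl$.

Let $Y\subset\Fl$ be a smooth connected closed subvariety near which $\calW$ is defined. (The general notion of a \emph{weight sheaf along $Y$} is in \S\ref{ss:weights}.) We set
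\[ \sM_\calW(Y)=\{\,\calO_\Fl\text{-linear and }\fg\text{-equivariant maps }\pi^{-1}\calW|_{X_Y}\to\calO^\la|_{X_Y}\,\}. \]
For algebraic $W$, these are the sections of an automorphic vector bundle which are defined near $X_Y$ and come from finite level. In particular $\sM^\cl_W:=\sM_\calW(\Fl)$ is the space of classical forms of weight $W$ and any level at $p$. We call $\sM^\dagger_W:=\sM_\calW(\{x\})$ the space of overconvergent forms at $x$. For the modular curve and $x\in\bbP^1(\bbQ_p)$ this is the definition of \cite{Howe}, without the cuspidality condition. Locally analytic forms of a general $p$-adic weight correspond to taking for $W$ a Verma module of $\fm$; compare \cite[\S4.6]{BCGP}.

Multiplying a form by an algebraic local cohomology class and forgetting supports gives a cup product
\begin{equation}\label{eq:cup} \sM_\calW(Y)\otimes H^d_Y(\Fl,\calW)\to\tH^{d,\la},\qquad f\otimes v\mapsto c_f(v). \end{equation}
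For $Y=\{x\}$, the local cohomology group is the generalized Verma module
\[ V_W=U(\fg)\otimes_{U(\fp)}\bigl(W\otimes(\det\fu)^{-1}\bigr) \]
of highest weight $\Lambda-\rho$. For the modular curve, \eqref{eq:cup} is then Howe's pairing.

\subsection{The main results}
The center $Z(\fm)$ of $U(\fm)$ acts on $\calO^\la$ by the \emph{horizontal action} of \cite{Pan,RC}, which commutes with $\fg$. We write $\tH^{d,\la}[\Lambda]$ for the subspace on which it acts as it does on $W$. The Sen operator is one of the horizontal operators \cite{RC}, so this eigenspace plays the role of the Hodge--Tate weight zero part in \cite{Howe}.

We fix a character $\varpi$ of $M^c$ that is \emph{positive}, meaning roughly that its automorphic line bundle is ample (see \S\ref{ss:inputs}), and put $m_\alpha=\langle\varpi,\alpha^\vee\rangle$. One can always take $\varpi=2\rho_\fu$. Suppose that $G=G^c$ has simply connected derived group, or that we are in the Hilbert modular case. Then one can arrange that
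\begin{equation}\label{eq:minimal} m_\alpha=2\text{ for short $\alpha\in\Phi_\fu$ in types $B$ and $C$},\qquad m_\alpha=1\text{ for all other }\alpha\in\Phi_\fu. \end{equation}
Our condition on the weight is
\begin{equation}\tag{$*$}\label{eq:star} \langle\Lambda,\alpha^\vee\rangle\notin\{0,-1,\dots,-m_\alpha\}\quad\text{for all }\alpha\in\Phi_\fu. \end{equation}

\begin{maintheorem}\label{thm:A}
Let $Y\subset\Fl$ be a smooth connected closed subvariety, and let $\calW$ be a weight sheaf along $Y$ whose parameter $\Lambda$ satisfies \eqref{eq:star}. Then $f\mapsto c_f$ is an isomorphism
\[ \sM_\calW(Y)\xrightarrow{\ \sim\ }\Hom_\fg\bigl(H^d_Y(\Fl,\calW),\,\tH^{d,\la}[\Lambda]\bigr). \]
In particular,
\begin{equation}\label{eq:hw} \sM^\dagger_W\xrightarrow{\ \sim\ }\Hom_\fg\bigl(V_W,\,\tH^{d,\la}[\Lambda]\bigr). \end{equation}
\end{maintheorem}

If $W$ is a Verma module, the target of \eqref{eq:hw} is the space of all highest weight vectors of weight $\Lambda-\rho$ in $\tH^{d,\la}[\Lambda]$.

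We turn to the kernel of the pairing. Let $V_W'$ be the maximal proper submodule of $V_W$. The variety $\Fl$ is a product of flag varieties of simple groups, and we call those of positive dimension its \emph{factors}.

\begin{maintheorem}\label{thm:B}
Let $K$ be the kernel of $\sM_W^\dagger\otimes V_W\to\tH^{d,\la}$, and let $f\in\sM_W^\dagger$.
\begin{enumerate}
\item If \eqref{eq:star} holds, then $K\subset\sM_W^\dagger\otimes V_W'$. If $W$ is simple and $\langle\Lambda,\alpha^\vee\rangle\notin\bbZ_{\geq-m_\alpha}$ for all $\alpha\in\Phi_\fu$, then $K=0$.
\item Suppose $W$ is algebraic and $\langle\Lambda,\alpha^\vee\rangle>0$ for all $\alpha\in\Phi_\fu$. Then $V_W/V_W'=H^d(\Fl,\calW)$, and $f\otimes V_W'\subset K$ if and only if $f$ is classical.
\item Suppose $W$ is algebraic and $\langle\Lambda,\alpha^\vee\rangle\geq0$ for all $\alpha\in\Phi_\fu$, with equality for exactly one root $\beta$. Let $Y$ be the copy through $x$ of the factor of $\Fl$ to which $\beta$ belongs. Then $f\otimes V_W\subset K$ if and only if $f$ extends to an element of $\sM_\calW(Y)$. If $\Fl$ has only one factor, this says that $f$ is classical.
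\item Suppose $\Fl$ is a projective space or a quadric threefold. Then $K=\sM_W^\cl\otimes V_W'$ in case \textup{(2)}, and $K=\sM_W^\cl\otimes V_W$ in case \textup{(3)}.
\end{enumerate}
\end{maintheorem}

\begin{remark}
For Hilbert modular forms of infinitesimal weight $(k_\tau)$, condition \eqref{eq:star} says that $k_\tau\notin\{0,1\}$ for all $\tau$. For Siegel modular forms of infinitesimal weight $(k_1,\dots,k_g)$ it says that
\[ k_i-i\notin\{0,-1\},\qquad k_i+k_j-i-j\notin\{0,-1,-2\}\quad(i<j). \]
For $g=2$, Theorem \ref{thm:B}(4) gives the kernel in every classical weight $k_1\geq k_2\geq2$.
\end{remark}

\begin{remark}\label{rem:cusp}
On cusp forms the pairing lifts to compactly supported completed cohomology, so the injectivity statements hold there as well. For cusp forms on the modular curve the proofs allow $m_\alpha=0$ (see \S\ref{ss:curve}). This recovers the kernels computed in \cite[Theorem A]{Howe}, together with the case of weight one.
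\end{remark}

\begin{remark}\label{rem:sharp}
Neither $0$ nor $-1$ can be dropped from \eqref{eq:star}. For $0$, apply Theorem \ref{thm:B}(3) to a classical modular form of weight one. For $-1$, take $f=1$ on any Shimura variety. Then $c_f$ factors through $H^d(\Fl,\calO)=0$, while the numbers $\langle\Lambda,\alpha^\vee\rangle$ are negative integers, the largest being $-1$. So under \eqref{eq:minimal} the list of excluded values is the shortest possible in types $A$, $D$ and $E$.

We do not know whether the value $-2$ must be excluded for short roots. The same value is left open in the vanishing theorem of \cite{LP}. Also, for reducible $V_W$ outside case (4), we have no description of all of $K$ more explicit than the one given by \eqref{eq:hw}.
\end{remark}

\subsubsection{A Hartogs theorem}
A twisted form of Theorem \ref{thm:A} has the following consequence, in which no algebraic weight is excluded. Each factor of $\Fl$ contributes one simple root $\beta\in\Phi_\fu$, and the orbit of $x$ under the corresponding $\mathrm{SL}_2$ is a line in that factor.

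\begin{maincorollary}\label{cor:C}
Let $Y\subset\Fl$ be the product of these lines. For every algebraic $W$, the restriction map $\sM_W^\cl\to\sM_\calW(Y)$ is bijective.
\end{maincorollary}

For example, a Siegel modular form of any genus and any algebraic weight that is defined near the preimage of one such line is classical.

\subsubsection{The idea of the proof}
Howe composes his cup product with a restriction to the ordinary locus and finds multiplication by $1-k$. We carry out an infinitesimal version of this computation on $\Fl$, and find multiplication by
\[ \Delta(\Lambda)=\prod_{\alpha\in\Phi_\fu}\langle\Lambda,\alpha^\vee\rangle. \]
It follows that, where $\Delta$ is invertible, derived global sections are fully faithful on modules over the sheaf of differential operators acting on $\calO^\la$. This is a parabolic form of the derived localization theorem of Beilinson--Bernstein \cite{BB83}; for related results see \cite{BMR,BK}. Taylor expansions, as in \cite{BC,Pan}, identify $\sM_\calW(Y)$ with a space of morphisms in the derived category of such modules. It remains to discard completed cohomology in degrees less than $d$, which we do by the method of Lan--Pan. This last step accounts for the negative integers in \eqref{eq:star}.

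\subsection{Organization}
Section \ref{sec:flag} contains the algebra on the flag variety. In \S\ref{sec:shimura} we recall the properties of $\calO^\la$ and construct Taylor expansions. In \S\ref{sec:pairings} we define the cup product and prove Theorem \ref{thm:A}. In \S\ref{sec:kernel} we prove Theorem \ref{thm:B} and Corollary \ref{cor:C}.

\section{Constructions on the flag variety}\label{sec:flag}

\subsection{Differential operators}
Since the Hodge cocharacter is minuscule, $\fu$ is abelian. Write $\Phi_\fu=\{\alpha_1,\dots,\alpha_d\}$, and choose root vectors $e_i,f_i$ for $\pm\alpha_i$ with $[e_i,f_i]=\alpha_i^\vee$. The map $z=\sum z_if_i\mapsto\exp(z)x$ identifies $\mathbb{A}^d$ with an open subset $\Omega\subset\Fl$. A \emph{big cell} is a translate of $\Omega$. We write $\Weyl\supset\Weyl_M$ for the Weyl groups of $G$ and $M$.

Let $\fu^0\subset\calO\otimes\fg$ be the subbundle whose fiber at a point is the nilradical of its stabilizer. Let $\tD$ be the quotient of the smash product $\calO\otimes U(\fg)$ by the ideal generated by $\fu^0$. Thus a $\tD$-module is an $\calO$-module with a compatible action of $\fg$ under which $\fu^0$ acts by zero. By a $\tD$-module on $X$ we mean a $\pi^{-1}\tD$-module. Tensor products of sheaves are over $\calO=\calO_\Fl$, and we omit $\pi^{-1}$ in them.

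Over $\Omega$, the sections $\Ad(\exp z)m$ with $m\in\fm$ commute with $\calO$ and with the $f_i$. This gives the standard identification
\[ \tD|_\Omega=\calD_\Omega\otimes_C U(\fm), \]
where $\calD$ denotes ordinary differential operators, and likewise on every big cell. Expanding $\Ad(\exp(-z))e_i=e_i-[z,e_i]+\frac12[z,[z,e_i]]$, we find
\begin{equation}\label{eq:action} f_i=-\frac{\partial}{\partial z_i}\otimes1,\qquad e_i=\sum_j z_j\otimes[e_i,f_j]+v_i\otimes1, \end{equation}
where $v_i$ is a vector field whose coefficients are quadratic forms in $z$.

The subalgebras $1\otimes Z(\fm)$ glue to a central subalgebra of $\tD$, and this defines the horizontal action. We identify $Z(\fm)$ with $C[\fh^*]^{\Weyl_M}$ so that $\zeta$ acts on a highest weight module of parameter $\Lambda$ by $\zeta(\Lambda)$. With this normalization, $Z(\fg)$ maps to $\tD$ through the Harish-Chandra inclusion $C[\fh^*]^{\Weyl}\subset C[\fh^*]^{\Weyl_M}$. Put
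\[ \tU=U(\fg)\otimes_{Z(\fg)}Z(\fm),\qquad \Delta=\prod_{\alpha\in\Phi_\fu}\alpha^\vee\in Z(\fm). \]

\begin{lemma}\label{lem:sections}
$R\Gamma(\Fl,\tD)=\tU$.
\end{lemma}
\begin{proof}
This is well known (cf.\ \cite{BMR,BK}). For the analogous sheaf $\tD_\calB$ on the full flag variety $\calB$, one has $R\Gamma(\calB,\tD_\calB)=U(\fg)\otimes_{Z(\fg)}C[\fh^*]$ by \cite{BB81,Mil}. Over a big cell, $q:\calB\to\Fl$ is a product with the full flag variety of $M$. The same theorem for $M$ therefore gives $Rq_*\tD_\calB=\tD\otimes_{Z(\fm)}C[\fh^*]$. So $\tU\to R\Gamma(\Fl,\tD)$ becomes an isomorphism after tensoring with the free $Z(\fm)$-module $C[\fh^*]$.
\end{proof}

\subsection{Weight sheaves and local cohomology}\label{ss:weights}
Let $Y\subset\Fl$ be a smooth connected closed subvariety, of codimension $c$.

\begin{definition}
A \emph{weight sheaf along $Y$ of parameter $\Lambda$} is a $\tD$-module $\calW$ on a union of big cells covering $Y$, with the following property. On each of these cells, $\calW\cong\calO\otimes_CW$ for an $\fm$-module $W$ on which $Z(\fm)$ acts through $\Lambda$.
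\end{definition}

A highest weight module $W$ gives the weight sheaf $\calO_\Omega\otimes_CW$ along $\{x\}$. If $W$ is finite dimensional and its highest weight is integral on all coroots of $\fg$, this extends to a homogeneous vector bundle on $\Fl$, which is a weight sheaf along every $Y$. One can also take exterior products of these two examples.

By a \emph{dominant character} we mean a dominant integral weight $\eta$ that vanishes on the coroots of $\fm$. Let $\calO_\eta$ be the homogeneous line bundle with fiber $\eta$ at $x$. Its inverse is globally generated. For a $\tD$-module $\calA$ we write $\calA_\eta=\calA\otimes\calO_\eta$. If $\calW$ has parameter $\Lambda$, then $\calW_\eta$ has parameter $\Lambda+\eta$.

Choose sections $s_1,\dots,s_r$ of an ample line bundle with common zero set $Y$, and form the extended \v{C}ech complex
\[ \calC_Y=\Bigl[\calO\to\bigoplus_i\calO[1/s_i]\to\bigoplus_{i<j}\calO[1/s_is_j]\to\cdots\Bigr]. \]
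It is a complex of $\calO$-flat $\calD$-modules, and it maps to $\calO$. Its only cohomology sheaf is $\delta_Y=\mathcal{H}^c_Y(\calO)$, in degree $c$. Suppose $t_1,\dots,t_d$ are \'etale coordinates with $Y=\{t_1=\dots=t_c=0\}$, and let $\partial_i$ be the dual vector fields. Then $\delta_Y$ is generated by $\xi=1/(t_1\cdots t_c)$, and
\begin{equation}\label{eq:delta} \delta_Y=\calD/\calD(t_1,\dots,t_c,\partial_{c+1},\dots,\partial_d). \end{equation}

For a weight sheaf $\calW$, the extension by zero of $\calW\otimes\delta_Y$ is a quasi-coherent $\tD$-module on $\Fl$, and
\[ R\Gamma_Y(\Fl,\calW)=R\Gamma(\Fl,\calW\otimes\delta_Y)[-c]. \]
This complex has no cohomology above degree $d$, since $\dim Y=d-c$.

For $Y=\{x\}$ we write $\delta=\delta_{\{x\}}$ and use the coordinates $z_i$. By \eqref{eq:action}, the module $H^d_{\{x\}}(\Fl,\calW)=\delta\otimes_CW$ is free over $C[f_1,\dots,f_d]$ on $\xi\otimes W$, and $\fu$ kills $\xi\otimes W$. The subalgebra $\fm\subset\fg$ acts on $\xi\otimes W$ as on $W\otimes(\det\fu)^{-1}$. Hence $H^d_{\{x\}}(\Fl,\calW)=V_W$.

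\subsection{A determinant, and localization}
The next statement is our substitute for the computation of the boundary map in \cite[\S4.4]{Howe}.

\begin{proposition}\label{prop:det}
Let $\calK$ be a bounded above complex of $\tD$-modules on $\Fl$ with quasi-coherent cohomology. If $R\Gamma(\Fl,\calK)=0$, then $\Delta$ kills the cohomology of the derived fiber of $\calK$ at $x$.
\end{proposition}
\begin{proof}
Put $D=\calD(\Omega)$ and $A=D\otimes U(\fm)$, and filter $A$ by $F_nA=D\otimes U_n(\fm)$. Let $K(e)$ and $K(z)$ be the Koszul complexes of free right $A$-modules for left multiplication by the commuting families $(e_i)$ and $(z_i)$. For a complex $N$ of left $A$-modules, $K(e)\otimes_AN$ computes the $\fu$-homology of $N$, and $K(z)\otimes_AN$ computes its derived fiber at $x$.

Each $F_nA$ is a free left $C[z]$-module, so the Koszul complex of $(z_i)$ on $F_nA$ is exact in positive degrees. Moreover $e_i\in\sum_jz_jF_1A$ by \eqref{eq:action}. By induction on $n$ we obtain a chain map
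\[ \phi:K(e)\to K(z) \]
which is the identity in degree $0$, and whose matrix in degree $n$ has entries in $F_nA$. In degree $d$ it is left multiplication by some $a\in F_dA$.

\emph{Step 1: a central element.} Let $E$ be an $\fm$-module. The subspace $\xi\otimes E$ of the $A$-module $\delta\otimes_CE$ is killed by the $e_i$, and it is exactly the joint kernel of the $z_i$. Since $\phi$ takes $d$-cycles to $d$-cycles, $a$ preserves this subspace. The case $E=U(\fm)$ shows that
\[ a(\xi\otimes v)=\xi\otimes\Delta'v\qquad(v\in E) \]
for an element $\Delta'\in U_d(\fm)$ independent of $E$. Any two chain maps $K(e)\to K(z)$ equal to the identity in degree $0$ are homotopic, so $\Delta'$ does not depend on $\phi$. The group $M$ acts on $A$ and on both complexes, and it preserves the line $C\xi$. It acts on $e_1\wedge\dots\wedge e_d$ and on $z_1\wedge\dots\wedge z_d$ by the same character. Conjugating $\phi$ by $M$ therefore shows that $\Delta'\in Z(\fm)$.

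\emph{Step 2: the proposition holds with $\Delta'$ in place of $\Delta$.} Represent $R\Gamma(\Omega,\calK)$ by a bounded above complex $N$ of free $A$-modules. Then $R\Gamma_{\{x\}}(\Omega,\calK)$ is represented by $N'=(\delta\otimes_{C[z]}N)[-d]$. The terms of $N'$ are supported at $x$. By Kashiwara's lemma, $N'=\delta\otimes_CE^\bullet$ for a complex $E^\bullet$ of $\fm$-modules. Let
\[ \iota:E^\bullet[d]\to K(e)\otimes_AN' \]
be the inclusion of $\xi\otimes E^\bullet$ in Koszul degree $d$. The corresponding inclusion into $K(z)\otimes_AN'$ is a quasi-isomorphism, and the natural morphism $N'\to N$ is an isomorphism on derived fibers at $x$. By Step 1, the composite
\[ E^\bullet[d]\xrightarrow{\ \iota\ }K(e)\otimes_AN'\longrightarrow K(e)\otimes_AN\xrightarrow{\ \phi\ }K(z)\otimes_AN \]
is thus $\Delta'$ followed by a $U(\fm)$-linear isomorphism in the derived category. On the other hand, in the derived category of $U(\fg)$-modules, $N'\to N$ factors through $R\Gamma(\Fl,\calK)=0$. So the middle arrow is zero, and $\Delta'$ kills the cohomology of the fiber.

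\emph{Step 3: $\Delta'=\Delta$.} Pass to symbols in $\mathrm{gr}\,A=D\otimes S(\fm)$. Then $\phi$ induces a chain map from the Koszul complex of the elements $\sum_jz_j[e_i,f_j]$ to that of the $z_j$. The exterior powers of the matrix $([e_i,f_j])$ give another such map, and the two are homotopic. Hence the symbol of $\Delta'$ in $S^d(\fm)$ is $\det([e_i,f_j])$. The off-diagonal entries of this matrix lie in root spaces, and the diagonal entries are the $\alpha_i^\vee$. So, as a polynomial on $\fh^*$, the element $\Delta'$ has degree $d$ and leading term $\Delta$.

It remains to show that $\Delta'$ vanishes on the hyperplane $\alpha^\vee=0$ for each $\alpha\in\Phi_\fu$. The integral points $\Lambda$ of this hyperplane which are regular for $\Weyl_M$ are Zariski dense in it. Such a point is $\Weyl_M$-conjugate to the parameter of a homogeneous vector bundle $\calW\neq0$. Since $\Lambda$ is singular, $R\Gamma(\Fl,\calW)=0$ by Bott's theorem. Step 2, applied to $\calW$, gives $\Delta'(\Lambda)=0$.
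\end{proof}

We write $\Hom_D$ for morphisms in the derived category of $\tD$-modules on $X$.

\begin{proposition}\label{prop:loc}
Let $\calN$ be a quasi-coherent $\tD$-module on $\Fl$ on which $\Delta$ is invertible. Then for every $\tD$-module $\calA$ on $X$ and every $n\in\bbZ$, taking cohomology gives a bijection
\[ \Hom_D(\pi^{-1}\calN[n],\calA)\xrightarrow{\ \sim\ }\Hom_{D(\tU)}\bigl(R\Gamma(\Fl,\calN)[n],R\Gamma(X,\calA)\bigr). \]
\end{proposition}
\begin{proof}
The functor $R\Gamma(\Fl,-)$ has the left adjoint $\Loc=\tD\otimes^L_{\tU}-$, and $R\Gamma(X,-)$ has the left adjoint $\pi^{-1}\Loc$. So it suffices to show that the cone $\calK$ of the counit $\Loc R\Gamma(\Fl,\calN)\to\calN$ is zero.

The unit $V\to R\Gamma(\Fl,\Loc V)$ is an isomorphism for free modules $V$, by Lemma \ref{lem:sections}. As $\Fl$ has finite cohomological dimension, it is an isomorphism for all bounded above complexes. It follows that $R\Gamma(\Fl,\calK)=0$. Also $\Delta$ is invertible on $\calK$. By Proposition \ref{prop:det}, the derived fiber of $\calK$ at $x$ is zero.

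This argument is purely algebraic. It applies at every closed point, and after extending scalars to any algebraically closed field containing $C$. So the derived fibers of $\calK$ vanish at all points of the noetherian scheme $\Fl$. This forces $\calK=0$ \cite[Lemma 2.12]{Neeman}.
\end{proof}

\subsection{Translation}
The following splitting argument goes back to \cite{BB81}. Its application to completed cohomology, including the use of the horizontal action, is due to Lan--Pan \cite[\S5]{LP}. We give the proof because we will need the map $\sigma$ itself.

Let $\eta$ be a dominant character, and let $F=H^0(\Fl,\calO_\eta^{-1})$, the simple module of lowest weight $-\eta$. For a $\tD$-module $\calA$ on $\Fl$ or on $X$, evaluation of sections gives a surjection
\[ \ev:\calA_\eta\otimes_CF\to\calA. \]
On the source we let $\fg$ act diagonally, and we let $Z(\fm)$ act through $\calA$ alone. These two actions commute.

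\begin{lemma}\label{lem:translation}
Suppose that $\langle\Lambda,\alpha^\vee\rangle\notin\{-1,\dots,-\langle\eta,\alpha^\vee\rangle\}$ for all $\alpha\in\Phi_\fu$. Then there are elements $\zeta\in Z(\fg)$ and $q\in Z(\fm)[T]$, and a map $\sigma:\calA\to\calA_\eta\otimes_CF$ functorial in $\calA$, such that
\[ \sigma\circ\ev=q(\zeta),\qquad \ev\circ\sigma=b. \]
Here $b\in Z(\fm)$ is the value of $q$ at the image of $\zeta$ in $Z(\fm)$, and $b(\Lambda)\neq0$.
\end{lemma}
\begin{proof}
The hypothesis says that, for the root system of integral roots of $\Lambda$, the weight $\Lambda$ lies in the closure of the facet of $\Lambda+\eta$. Jantzen's lemma \cite[Lemma 7.5]{Hum} then shows that $\Lambda+\eta+\nu\notin\Weyl\Lambda$ for every weight $\nu\neq-\eta$ of $F$. Choose $\zeta\in Z(\fg)$ with $\zeta(\Lambda)\neq\zeta(\Lambda+\eta+\nu)$ for all these $\nu$, and put
\[ q(T)=\prod_{\nu\neq-\eta}\bigl(T-\zeta(\,\cdot+\eta+\nu)\bigr), \]
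with weights counted with multiplicity. The coefficients of $q$ are $\Weyl_M$-invariant, and $b(\Lambda)\neq0$.

The kernel of $\ev$ has a filtration, stable under both actions, with graded pieces $\calA\otimes\mathcal{E}$. Here $\mathcal{E}$ runs over homogeneous bundles attached to simple $\fm$-modules $E$, and the weights of all the $E$ together are the $\eta+\nu$ with $\nu\neq-\eta$. Each piece is a $\tD$-module. So on a big cell, $\zeta$ acts on it as the element $\zeta\in Z(\fm)$ does for the diagonal action of $\fm$ on $\calA\otimes_CE$.

By Kostant's theorem \cite{Kostant}, this operator is a root of $\prod_\mu(T-\zeta(\,\cdot+\mu))$, where $\mu$ runs over the weights of $E$. (This is an identity in $U(\fm)\otimes\mathrm{End}(E)$, which can be checked on finite dimensional simple modules.) Hence $q(\zeta)$ kills the kernel of $\ev$, so it factors uniquely as $\sigma\circ\ev$. Finally $\ev\circ q(\zeta)=b\circ\ev$, which gives $\ev\circ\sigma=b$.
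\end{proof}

\section{Constructions on Shimura varieties}\label{sec:shimura}

\subsection{Locally analytic functions}\label{ss:inputs}
Let $\widehat{\calO}$ be the completed structure sheaf at infinite level. For a quasi-compact open $S\subset X$, the Banach algebra $\widehat{\calO}(S)$ carries an action of a compact open subgroup of $G(\bbQ_p)$, and $\calO^\la(S)$ is its subalgebra of locally analytic vectors. Let $\calI^\la\subset\calO^\la$ be the ideal of functions vanishing on the boundary. The map $\pi$ factors through the adic space attached to $\Fl$, and pullback of functions is a $\fg$-equivariant map $\pi^{-1}\calO\to\calO^\la$.

\begin{theorem}[Rodr\'iguez Camargo {\cite[\S\S4, 6]{RC}}]\label{thm:RC}\hfill
\begin{enumerate}
\item The subbundle $\fu^0$ acts by zero on $\calO^\la$. Thus $\calO^\la$ and $\calI^\la$ are $\tD$-modules.
\item The groups $H^i(X,\calO^\la)$ and $H^i(X,\calI^\la)$ are the locally analytic vectors in completed cohomology and in compactly supported completed cohomology, with coefficients in $C$.
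\item For algebraic $W$, the pullback of $\calW^\vee$ to $\widehat{\calO}$ is equivariantly isomorphic, up to a Tate twist, to the pullback from finite level of the canonical extension of the corresponding automorphic vector bundle.
\end{enumerate}
\end{theorem}

A locally analytic vector killed by $\fg$ is smooth. So part (3) gives the description of $\sM_\calW(Y)$ for algebraic $W$ stated in \S\ref{ss:summary}.

We call a character $\varpi$ of $M^c$ \emph{positive} if $\langle\varpi,\alpha^\vee\rangle>0$ for all $\alpha\in\Phi_\fu$, and a positive power of the automorphic line bundle corresponding to $\calO_\varpi^{-1}$ descends to an ample line bundle on the minimal compactification. The character $2\rho_\fu$ gives the log canonical bundle, which is positive by Baily--Borel. Under the assumptions made for \eqref{eq:minimal}, we may take for $\varpi$ an extension to $M^c$ of the sum of the fundamental weights of the simple roots in $\Phi_\fu$; on each $\bbQ$-simple factor this sum is proportional to $2\rho_\fu$. Compare \cite[\S5]{LP} and, in the Hilbert case, \cite[\S2.1]{PanH}.

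The following theorem is deduced in \cite{LP} from Bhatt's Kodaira vanishing theorem in mixed characteristic.

\begin{theorem}[Lan--Pan {\cite[Theorem 4.3.4]{LP}}]\label{thm:LP}
If $\varpi$ is positive, then $H^i(X,\calO^\la_\varpi)=0$ for $i<d$.
\end{theorem}

\subsection{Taylor expansions}
Let $y\in X$, and choose a big cell containing $\pi(y)$. Let $t_1,\dots,t_d$ be \'etale coordinates near $\pi(y)$ such that $t_1,\dots,t_c$ vanish at $\pi(y)$. The dual vector fields $\partial_i$ act on $\tD$-modules through $\calD\subset\calD\otimes U(\fm)$.

\begin{definition}
A $\tD$-module $\calA$ on $X$ \emph{has Taylor expansions} if, for all such choices:
\begin{enumerate}
\item for $i\leq c$, multiplication by $t_i$ is injective on $\calA_y/(t_1,\dots,t_{i-1})$;
\item the joint kernel of $\partial_1,\dots,\partial_c$ in $\calA_y$ maps isomorphically to $\calA_y/(t_1,\dots,t_c)$.
\end{enumerate}
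\end{definition}

This property is preserved by twisting by $\calO_\eta$, which is trivial as a $\calD$-module on each big cell. The next lemma uses the expansion technique of Berger--Colmez \cite{BC} and Pan \cite{Pan}.

\begin{lemma}\label{lem:taylor}
The sheaves $\calO^\la$ and $\calI^\la$ have Taylor expansions.
\end{lemma}
\begin{proof}
Write $\calA$ for either sheaf. We claim that for $i\leq c$ the series
\[ P_i=\sum_{n\geq0}\frac{(-t_i)^n\partial_i^n}{n!},\qquad Q_i=\sum_{n\geq1}\frac{(-t_i)^{n-1}\partial_i^n}{n!} \]
define operators on $\calA_y$.

Let $G_k=G_0^{p^k}$, where $G_0\subset G(\bbQ_p)$ is a uniform open subgroup. For a quasi-compact open $S$ stable under $G_k$, let $B_k(S)$ be the space of $G_k$-analytic vectors in $\widehat{\calO}(S)$. We use the following facts from \cite[\S2]{BC} and \cite[\S2.1]{Pan}. The space $B_k(S)$ is a Banach algebra on which $\fg$ acts by bounded operators. Shrinking $S$ and increasing $k$ does not increase norms. For a fixed element and all large $k$, its norm in $B_k(S)$ equals its norm in $\widehat{\calO}(S)$.

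Given $a\in\calA_y$, choose $S\ni y$ and $k$ such that $B_k(S)$ contains $a$, the functions $t_j$, and the coefficients of the $\partial_j$ as $\calO$-linear combinations of elements of $\fg$. Then $\|\partial_i^na/n!\|\leq R^n\|a\|$ for some $R$. Since $t_i$ vanishes at $y$, its supremum norm on a smaller neighborhood $S'$ of $y$ is less than $1/R$. So its norm in $B_{k'}(S')$ is less than $1/R$ for large $k'$. Both series, applied to $a$, then converge in $B_{k'}(S')$, and the germs of their sums do not depend on the choices. The boundary ideal is closed, so the claim also holds for $\calI^\la$.

Computing term by term with $[\partial_i,t_i]=1$, we get
\[ \partial_iP_i=0,\qquad 1-P_i=t_iQ_i,\qquad Q_it_i=1. \]
In particular $P_it_i=0$, and $P_i$ is the identity on $\ker\partial_i$. Hence $t_i$ is injective and $\calA_y=\ker\partial_i\oplus t_i\calA_y$. The operators $t_j,\partial_j,P_j,Q_j$ with $j\neq i$ commute with $\partial_i$, so they preserve its kernel. We conclude by applying the same argument to $\ker\partial_1\cong\calA_y/t_1$, and so on.
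\end{proof}

\section{Pairings}\label{sec:pairings}

In this section $\calA$ is a $\tD$-module on $X$ with Taylor expansions, and $\calW$ is a weight sheaf along $Y$ of parameter $\Lambda$. We put
\[ \sM_\calW(Y,\calA)=\Hom_{\tD}(\pi^{-1}\calW|_{X_Y},\calA|_{X_Y}),\qquad\calN=\calW\otimes\delta_Y. \]
Thus $\sM_\calW(Y)=\sM_\calW(Y,\calO^\la)$. Twisting does not change these spaces:
\begin{equation}\label{eq:twist} \sM_{\calW_\eta}(Y,\calA_\eta)=\sM_\calW(Y,\calA). \end{equation}

\subsection{The cup product}
The complex $\calA\otimes\calC_Y$ is acyclic away from the closed set $X_Y$, so it is quasi-isomorphic to the pushforward of its restriction to $X_Y$. Therefore an element $f\in\sM_\calW(Y,\calA)$ defines a morphism in the derived category
\begin{equation}\label{eq:ftilde} \tilde f:\pi^{-1}\calN[-c]\simeq\pi^{-1}(\calW\otimes\calC_Y)\xrightarrow{f\otimes1}\calA\otimes\calC_Y\to\calA. \end{equation}
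We define $c_f:H^d_Y(\Fl,\calW)\to H^d(X,\calA)$ to be the induced map on $H^d$. It is $\tU$-linear.

For $Y'\subset Y$ we may choose equations so that there is a map $\calC_{Y'}\to\calC_Y$ over $\calO$. Hence the cup product with the restriction of $f$ to $X_{Y'}$ is the composite
\begin{equation}\label{eq:cores} H^d_{Y'}(\Fl,\calW)\to H^d_Y(\Fl,\calW)\xrightarrow{c_f}H^d(X,\calA). \end{equation}

\begin{remark}
For $d=1$ and $Y=\{x\}$, the map $c_f$ sends a principal part $v$ to the obstruction to finding a global meromorphic section of $\calA$ with principal part $f(v)$. Up to sign, this is the Mayer--Vietoris class of \cite{Howe}.

In general the construction is functorial in $(X,\pi,\calA,Y,\calW)$. So it is equivariant for $G(\mathbb{A}_f^p)$ in the colimit over tame levels and cone decompositions. For algebraic $W$ it is likewise equivariant for the stabilizer of $Y$ in $G(\bbQ_p)$.
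\end{remark}

\subsection{Forms as morphisms in the derived category}

\begin{lemma}\label{lem:local}
The map $f\mapsto\tilde f$ is a bijection $\sM_\calW(Y,\calA)\to\Hom_D(\pi^{-1}\calN[-c],\calA)$.
\end{lemma}
\begin{proof}
By the first condition in the definition of Taylor expansions, $\Tor_i^\calO(\calA,\calO_Y)=0$ for $i>0$. Locally, $\delta_Y$ is an increasing union of iterated extensions of free $\calO_Y$-modules. So $\Tor_i^\calO(\calA,\delta_Y)=0$ for $i>0$, and $\calA\otimes\calC_Y\simeq\calA\otimes\delta_Y[-c]$. Our map is then the composite
\[ \sM_\calW(Y,\calA)\to\Hom_{\tD}(\pi^{-1}\calN,\calA\otimes\delta_Y)\to\Hom_D(\pi^{-1}\calN[-c],\calA). \]

We first treat the second arrow. The cone of $\calA\otimes\calC_Y\to\calA$ is built from finitely many shifts of sheaves $\calA[1/s]$ with $s$ vanishing on $Y$. Such a sheaf is a module over the localization $\tD[1/s]$. Extension of scalars to $\tD[1/s]$ is the exact functor $\calO[1/s]\otimes-$, and it kills $\calN$. By adjunction $R\Hom(\pi^{-1}\calN,\calA[1/s])=0$, so the second arrow is bijective.

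The first arrow is obtained by taking global sections of a map of sheaves on $X_Y$. We may therefore work locally on $X_Y$, with $\calW=\calO\otimes_CW$ and with coordinates as in \eqref{eq:delta}. A section of the source is an $\fm$-linear map from $W$ to the joint kernel of $\partial_1,\dots,\partial_d$ in $\calA$. By \eqref{eq:delta}, a section of the target is an $\fm$-linear map from $W$ to the joint kernel of $t_1,\dots,t_c,\partial_{c+1},\dots,\partial_d$ in $\calA\otimes\delta_Y$. The arrow is induced by $a\mapsto a\otimes\xi$.

The Koszul complex of $t_1,\dots,t_c$ on $\delta_Y$ gives an exact sequence
\[ 0\to\calO_Y\,\xi\to\delta_Y\to\delta_Y^{\oplus c}\to\dots\to\delta_Y\to0. \]
All of its terms are Tor-independent of $\calA$, so it stays exact after tensoring with $\calA$. Hence the joint kernel of $t_1,\dots,t_c$ in $\calA\otimes\delta_Y$ is $(\calA/(t_1,\dots,t_c))\,\xi$. By the second condition in the definition of Taylor expansions, $a\mapsto a\otimes\xi$ maps the joint kernel of $\partial_1,\dots,\partial_c$ in $\calA$ isomorphically onto this sheaf. This isomorphism commutes with $U(\fm)$ and with $\partial_{c+1},\dots,\partial_d$. So the first arrow is bijective.
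\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}
We prove a more general statement.

\begin{proposition}\label{prop:main}
Let $\eta$ be a dominant character such that $H^i(X,\calA_\eta)=0$ for $i<d$. Suppose that $\langle\Lambda,\alpha^\vee\rangle\notin\{0,-1,\dots,-\langle\eta,\alpha^\vee\rangle\}$ for all $\alpha\in\Phi_\fu$. Then $f\mapsto c_f$ is an isomorphism
\[ \sM_\calW(Y,\calA)\xrightarrow{\ \sim\ }\Hom_{\tU}\bigl(H^d_Y(\Fl,\calW),H^d(X,\calA)\bigr). \]
\end{proposition}
\begin{proof}
The element $\Delta$ acts on $\calN$ by the non-zero scalar $\Delta(\Lambda)$. Lemma \ref{lem:local} and Proposition \ref{prop:loc} give
\[ \sM_\calW(Y,\calA)\xrightarrow{\ \sim\ }\Hom_{D(\tU)}\bigl(R\Gamma_Y(\Fl,\calW),R\Gamma(X,\calA)\bigr). \]

Take $b$ as in Lemma \ref{lem:translation}. Its action on $H^i(X,\calA)$ factors through $H^i(X,\calA_\eta)\otimes F$, so it is zero for $i<d$. On each $H^j_Y(\Fl,\calW)$ it acts by $b(\Lambda)\neq0$. Since $b$ is central in $\tU$, we get
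\[ \Ext^*_{\tU}\bigl(H^j_Y(\Fl,\calW),H^i(X,\calA)\bigr)=0\qquad\text{for all $j$ and all }i<d. \]
We may therefore replace $R\Gamma(X,\calA)$ by its truncation in degrees $\geq d$. The complex $R\Gamma_Y(\Fl,\calW)$ lies in degrees $\leq d$. So a morphism between the two is the same as a $\tU$-linear map on $H^d$.
\end{proof}

Theorem \ref{thm:A} is the case $\calA=\calO^\la$ and $\eta=\varpi$. The hypotheses hold by Theorem \ref{thm:RC}, Theorem \ref{thm:LP} and Lemma \ref{lem:taylor}. A $\tU$-linear map out of $H^d_Y(\Fl,\calW)$ is the same as a $\fg$-linear map with values in the $\Lambda$-eigenspace for the horizontal action. \qed

\section{Kernels and classicality}\label{sec:kernel}

\subsection{Composition factors}
Write $\Ver(\nu)$ and $L(\nu)$ for the Verma module and the simple module of highest weight $\nu-\rho$. We recall Jantzen's theorem on translation to a wall \cite[Theorems 7.6, 7.9]{Hum}. Let $\Lambda$ be dominant, regular and integral. Let $\Lambda_0$ be dominant and integral, with stabilizer $\{1,s_\gamma\}$ for a simple root $\gamma$. Then the exact translation functor $T$ from $\Lambda$ to $\Lambda_0$ satisfies
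\begin{equation}\label{eq:jantzen} T\Ver(w\Lambda)=\Ver(w\Lambda_0),\qquad TL(w\Lambda)=\begin{cases}L(w\Lambda_0)&\text{if }ws_\gamma<w,\\0&\text{if }ws_\gamma>w.\end{cases} \end{equation}
The next lemma is well known.

\begin{lemma}\label{lem:factors}
Let $W$ be a finite dimensional simple $\fm$-module whose parameter $\Lambda$ is dominant, regular and integral.
\begin{enumerate}
\item The map $V_W\to H^d(\Fl,\calW)=L(\Lambda)$ is surjective, with kernel $V_W'$.
\item If $L(w\Lambda)$ is a composition factor of $V_W$, then $w$ has minimal length in $\Weyl_Mw\Weyl_M$.
\item If $\Fl$ is a projective space or a quadric threefold, then $V_W'$ is simple.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The target is computed by the Borel--Weil--Bott theorem. The map is Serre dual to the map sending a global section of $\calW^\vee\otimes\Omega^d_\Fl$ to its Taylor series at $x$, which is injective.

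(2) Let $\gamma$ be a simple root of $\fm$. Since $\fm$ acts locally finitely on $V_W$, we have $s_\gamma w>w$. By Weyl's character formula for $\fm$,
\begin{equation}\label{eq:char} [V_W]=\sum_{u\in\Weyl_M}(-1)^{\ell(u)}[\Ver(u\Lambda)]. \end{equation}
After translation to the wall of $\gamma$, the terms for $u$ and $us_\gamma$ cancel. So this translation kills every composition factor of $V_W$, and $ws_\gamma>w$ by \eqref{eq:jantzen}.

(3) Simple factors of $\fg$ contained in $\fm$ play no role, so we may ignore them. Let $\beta$ be the simple root in $\Phi_\fu$. For a projective space there are two double cosets, with minimal elements $1$ and $s_\beta$. Each of $L(\Lambda)$ and $L(s_\beta\Lambda)$ occurs only once in $\Ver(\Lambda)$. Since $V_W$ is infinite dimensional, $V_W'=L(s_\beta\Lambda)$.

For the quadric, $\Weyl$ is dihedral and $\Weyl_M=\{1,s_\gamma\}$. The multiplicity of $L(w\Lambda)$ in $\Ver(u\Lambda)$ is then $1$ if $u\leq w$ and $0$ otherwise. By \eqref{eq:char}, the composition factors of $V_W$ correspond to the $w\not\geq s_\gamma$, that is, to $1$ and $s_\beta$.
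\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}
Write $V=V_W$ and $V'=V_W'$. The kernel $K$ is a $\fg$-submodule of $\sM_W^\dagger\otimes V$, where $\fg$ acts on the second factor. We will use that for a simple highest weight module $L$, every submodule of $\sM_W^\dagger\otimes L$ has the form $E\otimes L$ for a subspace $E\subset\sM_W^\dagger$.

\subsubsection{Part (1)}
Suppose that $K$ has non-zero image in $\sM_W^\dagger\otimes V/V'$. Then this image contains $f\otimes V/V'$ for some $f\neq0$. Now $K$ is a sum of weight spaces, and $V\to V/V'$ is bijective in the highest weight. So $f\otimes v\in K$ for a highest weight vector $v$ generating $V$. Thus $c_f=0$, which contradicts Theorem \ref{thm:A}.

For the second assertion it remains to see that $V$ is simple. A non-zero submodule contains a highest weight vector, of some weight $\Lambda_1-\rho$. By the theorem of Bernstein--Gelfand--Gelfand \cite[Theorem 5.1]{Hum}, $\Lambda_1$ is obtained from $\Lambda$ by a sequence of reflections in positive roots, each of which pairs with the current weight to a positive integer. No root in $\Phi_\fu$ pairs to a positive integer with an element of $\Weyl_M\Lambda$. So all of these reflections lie in $\Weyl_M$, and the vector lies in $\xi\otimes W$. Since $W$ is simple, the vector generates $V$.

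\subsubsection{Part (2)}
Apply Theorem \ref{thm:A} to both $\{x\}$ and $\Fl$. By \eqref{eq:cores}, the form $f$ is classical if and only if $c_f$ factors through $V\to H^d(\Fl,\calW)$. We conclude by Lemma \ref{lem:factors}(1).

\subsubsection{Part (3)}
Here $\Lambda$ is dominant and $\beta$ is a simple root. Write $\fg=\fg_1\times\fg_2$, where $\fg_1$ is the simple factor containing $\beta$. Correspondingly $\Fl=\Fl_1\times\Fl_2$, $\calW=\calW_1\boxtimes\calW_2$ and $V=V_1\otimes V_2$. By the K\"unneth formula and Bott's theorem,
\[ H^d_Y(\Fl,\calW)=H^{\dim\Fl_1}(\Fl_1,\calW_1)\otimes V_2=0. \]
So if $f$ extends to $Y$, then $c_f=0$ by \eqref{eq:cores}.

Conversely, suppose that $c_f=0$. Let $\eta$ be the fundamental weight of $\beta$, and put
\[ \calA^+=\calO^\la_\eta,\qquad\calW^+=\calW_\eta,\qquad V^+=H^d_{\{x\}}(\Fl,\calW^+)=V_1^+\otimes V_2. \]
The parameter $\Lambda^+=\Lambda+\eta$ is dominant and regular. The character $\varpi-\eta$ is dominant, and $\calA^+_{\varpi-\eta}=\calO^\la_\varpi$. So Proposition \ref{prop:main} applies to $\calA^+$ and $\calW^+$, along both $\{x\}$ and $Y$. By \eqref{eq:twist}, the form $f$ also gives a map
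\[ c_f^+:V^+\to H^d(X,\calA^+), \]
and it suffices to show that $c_f^+$ factors through $H^d_Y(\Fl,\calW^+)$. By Lemma \ref{lem:factors}(1) and the K\"unneth formula, this group is the quotient of $V^+$ by $(V_1^+)'\otimes V_2$.

Apply Lemma \ref{lem:translation} to $\Lambda$ and $\eta$. The morphism \eqref{eq:ftilde} is a zigzag of maps of complexes of $\tD$-modules, and its twist by $\calO_\eta$ defines $c_f^+$. Since $\sigma$ is functorial,
\[ (c_f^+\otimes1)\circ\sigma=\sigma\circ c_f=0. \]
Hence $c_f^+\otimes1$ kills the image of $\sigma\circ\ev=q(\zeta)$ on $V^+\otimes F$. On this module the coefficients of $q$ act by their values at $\Lambda$. As $b(\Lambda)\neq0$, the operator $q(\zeta)$ is invertible on the summand of $V^+\otimes F$ with generalized infinitesimal character $\Lambda$. That summand is $TV^+$, where $T$ is translation from $\Lambda^+$ to $\Lambda$. So $T$ kills the image $I$ of $c_f^+$.

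Let $L(w\Lambda^+)$ be a composition factor of $I$, and write $w=w_1w_2$ according to $\fg=\fg_1\times\fg_2$. By \eqref{eq:jantzen} we have $ws_\beta>w$. By Lemma \ref{lem:factors}(2) we have $ws_\gamma>w$ for every other simple root $\gamma$ of $\fg_1$. Hence $w_1=1$. But every composition factor of $(V_1^+)'\otimes V_2$ has $w_1\neq1$. So $c_f^+$ kills this submodule, as required.

\subsubsection{Part (4)}
In case (2), we have $K\subset\sM_W^\dagger\otimes V'$ by part (1), and $V'$ is simple by Lemma \ref{lem:factors}(3). So $K=E\otimes V'$ for some $E$, and $E=\sM_W^\cl$ by part (2).

In case (3), the modules $V$ and $TV^+$ have the same character, by \eqref{eq:jantzen} and Weyl's formula. The module $V^+$ has length two, and $T$ kills its finite dimensional quotient. So $V$ is simple by \eqref{eq:jantzen}. Thus $K=E\otimes V$ for some $E$, and $E=\sM_W^\cl$ by part (3). \qed

\subsection{Cusp forms on the modular curve}\label{ss:curve}
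For the modular curve, $H^0(X,\calI^\la)=0$ by Theorem \ref{thm:RC}(2). Also $H^0(X,\calI^\la_\varpi)\subset H^0(X,\calO^\la_\varpi)=0$. So Proposition \ref{prop:main} applies to $\calI^\la$ with $\eta=0$, and the proof of Theorem \ref{thm:B} goes through with $\calI^\la$ in place of $\calO^\la$. In infinitesimal weight $k$ we have $\langle\Lambda,\alpha^\vee\rangle=k-1$. The pairing into compactly supported completed cohomology is therefore injective for $k\notin\bbZ_{\geq1}$. Its kernel is $S_k^\cl\otimes V'$ for integers $k\geq2$, and $S_1^\cl\otimes V$ for $k=1$. This justifies Remark \ref{rem:cusp}.

\subsection{Proof of Corollary \ref{cor:C}}
Choose $n\geq1$ such that $\Lambda+n\varpi$ is dominant and regular, and put $\calW^+=\calW_{n\varpi}$. The character $n\varpi$ is positive. By Theorem \ref{thm:LP}, Proposition \ref{prop:main} applies to $\calO^\la_{n\varpi}$ and $\calW^+$, with $\eta=0$. In view of \eqref{eq:twist} and \eqref{eq:cores}, it suffices to show that the second map in
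\[ H^d_{\{x\}}(\Fl,\calW^+)\to H^d_Y(\Fl,\calW^+)\to H^d(\Fl,\calW^+) \]
is an isomorphism. It is surjective by Lemma \ref{lem:factors}(1).

We have $Y\cong(\bbP^1)^r$, where $r$ is the number of factors. The cokernel of the first map embeds in $H^r(Y\smallsetminus\{x\},\calW^+\otimes\delta_Y)$. This group is zero, because $Y\smallsetminus\{x\}$ is covered by $r$ affine opens and $\calW^+\otimes\delta_Y$ is a union of iterated extensions of coherent sheaves on $Y$. So $H^d_Y(\Fl,\calW^+)$ is a highest weight module on which $\fm$ acts locally finitely.

For each simple root in $\Phi_\fu$, the corresponding $\mathrm{SL}_2$ preserves $Y$, so it acts algebraically on this module. The module is therefore integrable for every simple root. Hence it is finite dimensional and simple, and the second map is an isomorphism. \qed

\end{document}
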